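# Online Algorithms for Reordering Buffers in Arbitrary Metric Spaces

Claude

*Autonomous unpublished manuscript*

## Abstract

In the *Reordering Buffer Problem* (RBP), requests arrive at points of a metric space and a single server must visit all of them. At most $k$ requests may be kept waiting, and the objective is to minimize the distance traveled. Published polylogarithmic competitive ratios for general metrics grow with the number $n$ of points or with the aspect ratio $\Delta$. The best published ratio in terms of $k$ alone is $O(k)$, even on the line.

We give a deterministic polynomial-time algorithm that is $O(\log k)$-competitive in every metric space. We also give a simpler algorithm that is $O(\log n)$-competitive in every $n$-point space. The resulting ratio $O(\log\min\{n,k\})$ improves both the deterministic bound $O(\log\Delta+\log\min\{n,k\})$ and the randomized bound $O(\log n\log k)$. When the adversary's buffer is larger by a constant factor, we show that the optimal ratio is $\Theta(\min\{k,\log n\})$.

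## 1 Introduction

In many systems the cost of a task depends on the task executed before it. A disk arm must travel between cylinders, and a paint shop must change colors between cars. A small buffer lets such a system postpone some tasks and execute similar ones together. RBP models the choice of which tasks to postpone.

**Uniform metrics.** Räcke, Sohler and Westermann [18] introduced the problem and gave an $O(\log^2k)$-competitive algorithm for uniform metrics. Englert and Westermann [11] reduced the ratio to $O(\log k)$. Adamaszek et al. [1] obtained $O(\sqrt{\log k})$, together with a deterministic lower bound of $\Omega(\sqrt{\log k/\log\log k})$.

**Lines and trees.** For $n$ equidistant points on a line, Gamzu and Segev [12] achieved ratio $O(\log n)$. A recent paper [7] lists this as still the best bound. For trees of hop-diameter $D$, Englert, Räcke and Westermann [10] achieved $O(D\log k)$, which Englert and Räcke [9] improved to $O(\log D+\log k)$.

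**General metrics.** Through tree embeddings, the results of [9, 10] give a randomized $O(\log n\log k)$-competitive algorithm. The work closest to ours is that of Kohler and Räcke [17], whose deterministic algorithm has ratio $O(\log\Delta+\min\{\log n,\log k\})$. For a fixed buffer, both ratios grow without bound with the space. This leaves open how far the elementary $O(k)$ bound, which holds in every space (see [6]), can be improved.

### 1.1 Our Contributions

Our main result, proved in Section 5, is a deterministic $O(\log k)$-competitive algorithm for all metric spaces. The space may be infinite and need not be known in advance. Section 4 gives the simpler $O(\log n)$-competitive algorithm, and Section 6 uses it to determine the optimal ratio against a larger buffer. For equal buffers, a roughly quadratic gap to the lower bound of [1] remains.

| Setting | Previous upper bound | This paper |
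|---|---|---|
| any space, in terms of $k$ | $O(k)$ | $\mathbf{O(\log k)}$ |
| $n$ points, deterministic | $O(\log\Delta+\log\min\{n,k\})$ [17] | $\mathbf{O(\log\min\{n,k\})}$ |
| $n$ points, randomized | $O(\log n\log k)$ [9] | $\mathbf{O(\log\min\{n,k\})}$ |
| $n$ equidistant points on a line | $O(\min\{k,\log n\})$ [12] | $\mathbf{O(\log\min\{n,k\})}$ |

*Table 1: Competitive ratios for RBP. The new bounds are all deterministic.*

We build on the technique of Bienkowski et al. [5] for multi-level aggregation. They serve a set when it *matures*, that is, when its waiting cost reaches its service cost. They enlarge each service by an *extra set* of comparable cost and charge through *overdue* nodes. If an urgent request is left out, then the extra set was full, and this is evidence of the adversary's cost.

RBP has no waiting costs, deadlines or tree. We create waiting costs with a virtual clock, and we regard a request as urgent when the server is moving away from it. Its extra set consists of all requests at a similar distance. If that set is too expensive, then the adversary's route contains a detour. We show that the detours at all scales add up to only $O(\log k)$ times the optimum.

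Several other ingredients have precedents. Buffered requests generate payments in [10, 11]. Our anchors adapt the terminals that Barman, Chawla and Umboh [4] defined on trees. Prize-collecting subroutines, and relocating the server towards served requests, appear in [3, 19], and the rent-or-buy rule for aggregation goes back to [16]. Cleaning up at every distance scale is used on the line in [7]. Our notion of excess comes from orienteering [8], and summing it over scales is in the spirit of Jones [15].

## 2 Preliminaries

**Definition of RBP.** The server starts at a point $p_0$ of a space with metric $d$. We identify a request with its point when measuring distances. After each arrival the server may move and serve pending requests. At most $k\ge2$ requests may remain pending before the next arrival, and all must be served when the input ends.

Some papers count the newest request as part of the buffer and serve one request at a time. This only shifts $k$ by one, since a batch can be executed lazily in the same order.

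The *adversary* follows a fixed optimal schedule, of cost $\mathrm{opt}$, moving directly from request to request. After each arrival it acts before the algorithm. A request is *overdue* if the adversary has served it and the algorithm has not. Unless stated otherwise, "pending" refers to the algorithm. Our bounds need no additive constant.

**Tours.** Let $\tau(M,x)$ be the length of a shortest closed tour through $M\cup\{x\}$. This function is monotone and subadditive in $M$, and $\tau(M,x)\le\tau(M,y)+2d(x,y)$.

**The maturity test.** The test takes a point $x$ and a set $Q$ of requests with weights $w\ge0$. It is deterministic and has two possible outcomes:

- It *returns* a nonempty set $S\subseteq Q$ and a closed tour through $S\cup\{x\}$ of length at most $4w(S)$.
- It *passes*. Then no request of $Q$ lies at $x$, and $w(M)\le\tau(M,x)$ for all $M\subseteq Q$.

Exhaustive search implements the test. For polynomial time, first return any request at $x$. If there is none, run the prize-collecting Steiner tree algorithm of Goemans and Williamson [13]. It finds a tree $T\ni x$ with
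$$\mathrm{len}(T)+2w(Q\setminus T)\le2\big(\mathrm{len}(T')+w(Q\setminus T')\big)$$
for every tree $T'\ni x$ on points of $Q\cup\{x\}$ (see [2] for this form of the guarantee). Taking $T'=\{x\}$ gives $\mathrm{len}(T)\le2w(Q\cap T)$, so we can return $Q\cap T$ if it is nonempty. If it is empty, taking $T'$ to be a minimum spanning tree of $M\cup\{x\}$ gives $w(M)\le\tau(M,x)$.

## 3 Reduction to Timely Requests

Both algorithms use the same mechanism to relieve a full buffer. In this section we describe it and reduce its analysis to requests that the algorithm and the adversary serve at about the same time.

**Credits.** A virtual *clock* advances only while $k+1$ requests are pending. Each pending request earns *credit* at rate $1$, starting from zero. In Section 4, some requests also earn a *bonus*, at constant rates that total at most $k+1$. In Section 5, a request may be *reset*, which erases its credit. The *weight* $w_\rho$ of a request $\rho$ is its credit plus its bonus.

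Let $q$ be the server's position. Between operations we maintain
$$w(M)\le\tau(M,q)\quad\text{for every set $M$ of pending requests.}\tag{1}$$
Arrivals and resets preserve (1).

**Services.** Procedure $\mathrm{Collect}(x)$ starts with $S=\emptyset$. As long as the test, applied at some $y\in S\cup\{x\}$ to the pending requests outside $S$, returns a set, this set is added to $S$. The returned tours combine into a closed tour through $S\cup\{x\}$ of length at most $4w(S)$. At termination,
$$w(M)\le\tau(M,y)\quad\text{for all $y\in S\cup\{x\}$ and all pending sets $M$ disjoint from $S$.}\tag{2}$$
Requests at the same point are always collected together. There are two kinds of *service*.

- An *overflow service* occurs when $k+1$ requests are pending. Let $r$ be the distance from $q$ to the nearest one. If $r>0$, advance the clock by a total of $r/(k+1)$, then $2r/(k+1)$, then $4r/(k+1)$, and so on, until the test at $q$ returns a set. Serve $S=\mathrm{Collect}(q)$, and move to the point $q'\in S$ minimizing $\sum_{\rho\in S}w_\rho d(q',\rho)$.
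- A *transfer to $x$* moves the server to $x$, serves $S=\mathrm{Collect}(x)$, and ends at $q'=x$.

By (2), both kinds restore (1). The test cannot pass once the advance exceeds $2r$, so there are $O(\log k)$ doublings. The first advance adds at most $2r\le\tau(M,q)$ to the weight of a nonempty set $M$. Each later advance at most doubles weights that have just passed the test. Thus, just before the server leaves $q$ in any service,
$$w(M)\le2\tau(M,q)\quad\text{for every pending set }M.\tag{3}$$

An overflow service costs at most $6w(S)$ and has $d(q,q')\le2w(S)$. When the input ends, we serve the remaining requests along a doubled minimum spanning tree, at cost at most $2\,\mathrm{opt}$.

**The guide.** We compare the server with a moving point, the *guide*. It starts at $p_0$, is at $\rho$ when the adversary serves $\rho$, and is at $x$ during each transfer to $x$. Let $\Lambda\ge\mathrm{opt}$ be the length of its walk. For a service of $S$ during which the guide is at $z$, let
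$$\pi(S)=\min_{M\subseteq S}\big(\tau(M,z)+w(S\setminus M)\big).$$
Let $W$ be the sum of $w(S)$ over all services.

**Lemma 3.1.** $W\le4\Lambda+20\sum_S\pi(S)$.

*Proof.* Use the potential $4d(q,z)$. It starts at zero, and the guide's moves increase it by at most $4\Lambda$. So it suffices to prove, for each service, that
$$w(S)+4d(q',z)-4d(q,z)\le20\pi(S).$$
Let $M$ attain $\pi=\pi(S)$. By (3),
$$w(S)\le2\tau(M,q)+w(S\setminus M)\le4d(q,z)+2\pi .$$
This settles transfers, where $q'=z$.

Consider an overflow service. If $M=\emptyset$, then $\pi=w(S)$, and the left side of the claim is at most $w(S)+4d(q,q')\le9\pi$. Otherwise fix $x\in M$. It is within $\tau(M,z)/2$ of $z$ and of every point of $M$, and within $2w(S)$ of every point of $S$. Hence $\sum_{\rho\in S}w_\rho d(x,\rho)\le2\pi w(S)$.

The same bound holds for $q'$, by its choice, so the triangle inequality gives $d(q',x)\le4\pi$. (If $w(S)=0$, all points of $S$ coincide.) Thus $4d(q',z)\le18\pi$, and the claim follows. ∎

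**Groups.** Consider a request served in a service, with credit $v>0$. Let $s$ and $o$ be the clock values at which the algorithm and the adversary serve it. Call it *early* if $o>s+80v$, *late* if $o<s-2v$, and *timely* otherwise.

A timely request has *class* $i$ if $2^i\le v<2^{i+1}$. A *group* $G$ consists of all requests of one class $i$ with the same value $m=\lfloor s/2^{i-1}\rfloor$. Let $v(G)$ be their total final credit, and let $S_G$ be the first service containing a member of $G$. The definitions give two facts.

- **(G1)** At $S_G$, every member is pending and has credit greater than $v-2^{i-1}\ge v/2$. In particular, $|G|\le k+1$ and $v(G)\le(k+1)2^{i+1}$.
- **(G2)** The values $s-v$, $s$ and $o$ of every member lie in the *window* $[(m-8)2^{i-1},(m+321)2^{i-1}]$. So the groups of one class split into $400$ families, each with disjoint windows.

Let $z_G$ be the guide's location at $S_G$, and put
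$$y_G=\min\{\tau(G,z_G),\,v(G)\}.$$
Let $B$ be the total bonus earned, and let $F$ be the total credit erased from overdue requests.

**Theorem 3.2.** $W\le6\Lambda+27(B+F)+80\sum_Gy_G$.

*Proof.* Let $X$ be the integral, over clock time, of the number of overdue requests. Let $Z$ be the same integral for the requests pending only for the adversary. While the clock runs, the algorithm holds more requests than the adversary, so $Z\le X$.

Credit earned by an overdue request is counted in $W$, is erased, or remains at the end. By (1), at most $2\Lambda$ remains. Therefore $Z\le W+F+2\Lambda$.

An early request contributes more than $80v$ to $Z$, so early requests have total credit at most $Z/80$. A late request earned more than $v$ between clock values $o$ and $s-v$, and this was erased while it was overdue. So late requests have total credit at most $F$.

To bound $\pi(S)$, let $M$ be the union of $G\cap S$ over the groups with $S_G=S$ and $y_G=\tau(G,z_G)$. By subadditivity, each such group contributes at most $y_G$ to $\tau(M,z)$. By (2), applied at a point of $G\cap S$, its members outside $S$ currently have credit at most $y_G$. By (G1), they contribute at most $2y_G$ to later services. Every other group contributes $v(G)=y_G$. Hence
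$$\sum_S\pi(S)\le B+\frac{W+F+2\Lambda}{80}+F+3\sum_Gy_G .$$
Substituting in Lemma 3.1 and rearranging proves the theorem. ∎

## 4 A Competitive Algorithm for $n$-Point Spaces

Assume that the space has $n\ge2$ points. Let $\mu=(k+1)/(300n)$.

**Algorithm OnlFinite.** Perform an overflow service whenever $k+1$ requests are pending. The oldest pending request at each point, called its *leader*, earns a bonus at rate $\mu$. There are no transfers or resets.

**Analysis.** The guide is the adversary's server, so $\Lambda=\mathrm{opt}$. We have $F=0$. The total bonus is at most $1/300$ of the total credit, so $B\le(W+2\Lambda)/300$.

Let $\theta_i=(k+1)2^{i+1}$ and $\eta_i=\mu2^i/(400n)$. Then $\theta_i/\eta_i=O(n^2)$. Consider a group $G$ of class $i$. The adversary's moves in its window form a connected graph containing $G$ and $z_G$. A spanning tree of this graph has fewer than $n$ edges. Doubling it, and using $y_G\le\theta_i$, gives
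$$y_G\le2n\eta_i+2\sum_e\min\{|e|,\theta_i\},$$
where $e$ ranges over the moves in the window of length $|e|>\eta_i$.

Each move $e$ lies in at most $400$ windows per class. The classes with $\theta_i\le|e|$ contribute a geometric series, and only $O(\log n)$ classes have $\eta_i<|e|<\theta_i$. So the second terms total $O(\log n)\Lambda$.

Charge the first term, $2n\eta_i=\mu2^i/200$, to the leader at the point of some member of $G$. This leader is served together with that member, after waiting for some time $v\ge2^i$. It has been a leader since its arrival, so its bonus is $\mu v$. It is charged by at most one group per class, and thus by at most $\mu v/100$ in total. Therefore
$$\sum_Gy_G\le W/100+O(\log n)\Lambda .$$
Theorem 3.2 now yields $W\le0.89W+O(\log n)\Lambda$. The algorithm pays at most $6W+2\,\mathrm{opt}$, which proves the following.

**Theorem 4.1.** *OnlFinite is $O(\log n)$-competitive in every $n$-point metric space.*

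## 5 A Competitive Algorithm for Arbitrary Spaces

### 5.1 Intuitions

In a large space, arbitrarily many classes can charge the same part of the adversary's route. The difficult case is a nearly straight route with requests waiting at many distance scales. Requests ahead of the server should be left alone, since it will reach them at no extra cost. Requests behind it should be served before they become expensive.

We track the route by a sequence of *anchors*. Whenever the anchor has moved a small fraction of $2^j$, we inspect the requests at distance about $2^j$. Resetting them protects those ahead. If one of them is falling behind, we serve them all. Both actions are taken only if the requests can be connected at cost $O(2^j)$. Otherwise no nearly straight route can visit them, and we obtain a detour to charge.

### 5.2 Algorithm

Let $\delta=2^{-13}$. Divide the input into *blocks* of $2k+1$ requests, numbered from $1$. The *anchor* $p_t$ is the request point of block $t$ that minimizes the radius of a ball around it containing $k+1$ requests of the block. The last block is incomplete, possibly empty, and includes the final clearing of the buffer.

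A pending request $\rho$ is *receding at $t$* if, for some $a<t$, it arrived in block $a+1$ or earlier and $d(\rho,p_a)\le d(\rho,p_t)/2$. Every integer $j$ has a *checkpoint*, initially $p_0$.

**Algorithm OnlMetric.** There are no bonuses. Perform an overflow service whenever $k+1$ requests are pending. After handling the last arrival of a complete block $t$, *close* the block as follows.

1. Transfer to $p_t$.
2. Each scale $j$ whose checkpoint is farther than $\delta2^j$ from $p_t$ *ticks*. Process the ticks in increasing order of $j$:
   - Move the checkpoint to $p_t$.
   - Let the *ring* be the set of pending requests $\rho$ with $2^j\le d(\rho,p_t)<4\cdot2^j$. It is *light* if a minimum spanning tree of the ring and $p_t$ has length at most $16\cdot2^j$, and *heavy* otherwise.
   - If the ring is light, reset all its requests. If, in addition, one of them is receding, serve the whole ring along the doubled tree and return to $p_t$.

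We call the last action a *sweep*. Sweeps preserve (1) and do not count as services. Only $O(k)$ scales have nonempty rings, and their checkpoints can be recomputed from the anchors. So the algorithm runs in polynomial time.

### 5.3 Notations

**The guide.** In block $t$, the guide starts at $p_{t-1}$, visits the requests as the adversary serves them, and moves to $p_t$ just before the closing. For the last block, let $p_t$ be the adversary's final location. Let $c_t$ be the length of this path, so that $\Lambda=\sum_tc_t$, and let $g_t=c_1+\dots+c_t$.

**Lemma 5.1.** $\Lambda\le5\,\mathrm{opt}$.

*Proof.* Let $\mathrm{opt}_t$ be the adversary's cost in block $t$, with $\mathrm{opt}_0=0$. During a complete block, the adversary serves all but at most $k$ of the block's requests. So the ball defining $p_t$ has radius at most $\mathrm{opt}_t$, and the adversary visits this ball during the block. It therefore ends the block within $2\,\mathrm{opt}_t$ of $p_t$. This gives $c_t\le2\,\mathrm{opt}_{t-1}+3\,\mathrm{opt}_t$ for every $t$. ∎

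**Lives.** The *life* of $\rho$ consists of the blocks from its arrival through the later of its two service times. Let $\lambda_\rho$ be the sum of $c_t$ over these blocks. Each block belongs to at most $\kappa=4k+1$ lives, so
$$\sum_\rho\lambda_\rho\le\kappa\Lambda.\tag{4}$$

**Extra visits.** For each $\rho$, consider in order the closings $t$ at whose start it is pending. Write $D=d(\rho,p_t)$. Give $\rho$ an *extra visit at $t$* if $\lambda_\rho>\kappa D$ and it has no earlier extra visit at any $a$ with $g_t-g_a\le\kappa D$.

The first extra visit of $\rho$ has $D<\lambda_\rho/\kappa$. Each later one has $D<(g_t-g_a)/\kappa$, where $a$ is the preceding one. By (4), the distances $D$ of all extra visits total at most $2\Lambda$.

**The walk $\Gamma$.** Write the guide's walk as a sequence of points. Call its entries *main positions*, and let $\partial_t$ be the position of $p_t$. Right after each $\partial_t$ with $t\ge1$, insert $p_{t-1},p_t$, followed by $\rho,p_t$ for each extra visit at $t$. The resulting walk $\Gamma$ has length at most $7\Lambda$.

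The *mileage* $g(\alpha)$ of a main position $\alpha$ is the length of the guide's walk up to $\alpha$. Positions inserted after $\partial_t$ have mileage $g_t$. By construction:

- **(V)** If $\rho$ is pending at the start of closing $t$ and $D=d(\rho,p_t)$, then either $\lambda_\rho\le\kappa D$, or $\rho$ has an extra visit at some $a\le t$ with $g_t-g_a\le\kappa D$. In both cases $\Gamma$ visits $\rho$ at a mileage within $\kappa D$ of $g_t$.

**Excess.** A *subsequence* $P$ of a walk is a nondecreasing list of $|P|$ positions. Its length is the sum of the distances between consecutive points. Its *excess* $\mathrm{exc}(P)$ is its length minus the distance between its first and last points. A family of subsequences is *ordered* if it can be listed so that each member ends no later than the next begins.

**Witnesses.** Let $\alpha$ be a main position and $R>0$. A *witness for $(\alpha,R)$* is a subsequence $P$ of $\Gamma$, with $|P|\le2\kappa$, such that

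- $\mathrm{exc}(P)=\Omega(R)$;
- all its points are within $O(\mathrm{exc}(P))$ of the point at $\alpha$;
- all its mileages are within $O(\kappa R)$ of $g(\alpha)$.

All hidden constants are absolute. A witness for $(\alpha,R)$ is also one for $(\alpha',R')$, with larger constants, if $R'=\Theta(R)$ and the two positions are within distance $O(R)$ and mileage $O(\kappa R)$. We carry any witness over in this way only a bounded number of times.

### 5.4 Competitive Analysis

The proof has three steps:

- We show that charges backed by witnesses total $O(\log k)\Lambda$ (Lemmas 5.2 and 5.3).
- We find witnesses and use them to bound $F$ and the cost of sweeps (Lemmas 5.4 and 5.5).
- We bound $\sum_Gy_G$ (Lemma 5.6) and apply Theorem 3.2.

**Two auxiliary bounds.** The first lemma applies to any walk in any metric space.

**Lemma 5.2.** *Consider a walk of length $L$, and let $\beta\ge2$ be a power of two. For each integer $i$, let $\mathcal P_i$ be an ordered family of subsequences. Suppose each $P\in\mathcal P_i$ has a value*
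$$x_P\le\min\{\mathrm{exc}(P)-2^i|P|/\beta,\ \beta2^i\}.$$
*Then the sum of all values is at most $(2\log_2\beta+1)L$.*

*Proof.* For $\eta>0$, consider the subsequences from the first to the last position of the walk. Let $V(\eta)$ be the maximum, over these, of the length minus $\eta$ times the number of inner entries. The function $V$ is nonincreasing, with values in $[0,L]$.

Fix $i$, and put $\eta=2^i/\beta$ and $\theta=2\beta2^i$. Let $U$ attain $V(\theta)$, with $u$ inner entries. Discard each member of $\mathcal P_i$ that has a position of $U$ strictly between its ends. At most $u$ members are discarded, and their total value is at most $\beta2^iu\le(\theta-\eta)u$.

Insert the remaining members into $U$. By the triangle inequality, inserting $P$ adds at least $\mathrm{exc}(P)$ to the length. Hence
$$V(\eta)\ge V(\theta)+(\theta-\eta)u+\sum_{P\text{ kept}}\big(\mathrm{exc}(P)-\eta|P|\big)\ge V(\theta)+\sum_{P\in\mathcal P_i}x_P .$$
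Since $\theta/\eta=2\beta^2$, summing over $i$ telescopes to the claimed bound. ∎

An *arc* is a subsequence of $\Gamma$ consisting of two main positions. Its length is at most the difference of their mileages.

**Lemma 5.3.** *Let $K\ge\kappa$. For each integer $i$, let $\mathcal A_i$ be an ordered family of arcs. Suppose each arc of $\mathcal A_i$ has length $R\in[2^i/K,K2^i]$ and an end $\alpha$ such that $(\alpha,R)$ has a witness. Then the total length of all arcs is $O(\log K)\Lambda$.*

*Proof.* Fix $i$. For each arc, take the smallest interval of positions containing the arc and its witness. Choose a minimal family $J_1,J_2,\dots$ of these intervals such that every arc is contained in some member. By minimality, we can number them so that both endpoints increase, and each member contains an arc contained in no other member.

The intervals $J_l$ and $J_{l+3}$ are disjoint. Otherwise the private arcs of $J_{l+1}$ and $J_{l+2}$ would both start before the right end of $J_l$ and end after it, which is impossible in an ordered family. So the intervals split into three families of disjoint intervals.

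Consider a chosen interval $J$, defined by an arc $A$ with end $\alpha$ and witness $P$. Let $\sigma\ge2^i/K$ be the total length of the arcs contained in $J$. All of them other than $A$ lie in the interval spanned by $P$ and $\alpha$. The mileage condition therefore gives $\sigma=O(K^22^i)$. The distance $D$ between the ends of $J$ is $O(\mathrm{exc}(P))$.

If $D>\sigma/2$, then $P$ has excess $\Omega(\sigma)$. If $D\le\sigma/2$, the ends of $J$ and of all arcs in $J$ form a subsequence with excess at least $\sigma/2$ and at most $4K\sigma/2^i$ entries. In both cases $J$ contains a subsequence with excess $\Omega(\sigma)$ and $O(K^2\sigma/2^i)$ entries.

For a sufficiently large $\beta=\Theta(K^2)$, this subsequence can be given value $\Omega(\sigma)$ in Lemma 5.2. Three applications of that lemma complete the proof. ∎

**Finding witnesses.** Part (b) of the next lemma is the key property of the algorithm. If a request should have been reset or swept and was not, then some ring was heavy, and that ring is a witness.

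**Lemma 5.4.** *(a) If $c_t=\Omega(R)$ and $c_t=O(\kappa R)$, then $(\alpha,R)$ has a witness for every main position $\alpha$ from $\partial_{t-1}$ to $\partial_t$.*

*For the other parts, let $\rho$ be pending right after closing $u$, and let $R=d(\rho,p_u)>0$.*

*(b) Let $a<u$. Suppose that $\rho$ arrived by block $a+1$, that $d(p_a,p_u)>2\delta R$, and that $g_u-g_a=O(\kappa R)$. If $\rho$ was not reset in closings $a+1,\dots,u$, or if $d(\rho,p_a)\le R/3$, then $(\partial_u,R)$ has a witness.*

*(c) If $\rho$ is overdue right after closing $u$, or if $\lambda_\rho>\kappa R$, then $(\partial_u,R)$ has a witness.*

*Proof.* (a) Take the main positions from $\partial_{t-1}$ to $\partial_t$, followed by the inserted copy of $p_{t-1}$. This closed subsequence has at most $3k+4$ entries and excess at least $c_t$. Its points and mileages are within $c_t$ of those of $\alpha$.

(b) Choose $j$ with $1.5\cdot2^j\le R<3\cdot2^j$. Let $b\in[a,u)$ be the largest index with $d(p_b,p_u)>2\delta R$. Scale $j$ ticks in some closing $t\in(b,u]$, since otherwise $p_b$ and $p_u$ would both be within $\delta2^j$ of the same checkpoint.

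As $d(p_t,p_u)\le2\delta R$, the ring of this tick contains $\rho$. If the ring were light, $\rho$ would be reset. If moreover $d(\rho,p_a)\le R/3$, it would be receding and would be swept. So under either hypothesis the ring is heavy.

For each request of the ring, choose a visit given by (V), and let $P$ list these visits in order. Joining $P$ to $p_t$ gives a spanning tree, so $P$ has length at least $(16-4)2^j$. Its ends are within $8\cdot2^j$ of each other, so $\mathrm{exc}(P)\ge4\cdot2^j$. Its points are within $O(R)$ of $p_u$, and its mileages are within $4\kappa2^j$ of $g_t\in[g_a,g_u]$. Thus $P$ is a witness.

(c) If $\lambda_\rho>\kappa R$, let $a$ be the index of the extra visit given by (V). Otherwise $\rho$ is overdue, and we let $a+1\le u$ be the block in which the adversary served it. In both cases $\rho$ arrived by block $a+1$, and $g_u-g_a\le\kappa R$. Also, $\Gamma$ contains the subsequence $p_a,\rho,p_a$ with mileages in $[g_a,g_u]$.

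If $d(\rho,p_a)>R/3$, this subsequence is a witness. Otherwise $d(p_a,p_u)\ge2R/3$, and (b) applies. ∎

**Charging resets and sweeps.** Call a tick *costly* if its ring is light and contains an overdue or receding request. Only costly ticks cause sweeps or contribute to $F$. At scale $j$, a sweep costs at most $32\cdot2^j$. By (1), the erased credit obeys the same bound.

**Lemma 5.5.** *The sum of $2^j$ over all costly ticks is $O(\log k)\Lambda$. Hence so are $F$ and the total cost of sweeps.*

*Proof.* In closing $t$, the scales with $\delta2^j\le c_t$ contribute at most $2c_t/\delta$. These contributions total $O(\Lambda)$.

Consider a costly tick in closing $t$ with $c_t<\delta2^j$. Let $t^-$ be the closing of the previous tick of scale $j$, or $0$ if there is none. The arc $(\partial_{t^-},\partial_t)$ has length in $(\delta2^j,2\delta2^j]$, and the arcs of one scale are ordered. By Lemma 5.3 with $K=\kappa/\delta$, it suffices to find a witness for $(\partial_t,2^j)$.

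Let $\rho$ be an overdue or receding request of the ring, and let $D=d(\rho,p_t)$. Since $c_t<\delta D$, the adversary does not serve $\rho$ in block $t$, and $R=d(\rho,p_{t-1})$ lies strictly between $D/2$ and $2D$. Whether overdue or receding, $\rho$ must therefore have arrived before block $t$.

If $\rho$ is overdue or $\lambda_\rho>\kappa R$, Lemma 5.4(c) gives a witness for $(\partial_{t-1},R)$, and hence for $(\partial_t,2^j)$.

Otherwise $\rho$ is receding, with some index $a$, and the adversary serves it after block $t$. Take $\partial_a$, $\partial_t$ and the main position of $\rho$. This subsequence has excess
$$d(p_a,p_t)+D-d(p_a,\rho)\ge D.$$
Its points are within $2D$ of $p_t$, and its mileages differ by at most $\lambda_\rho\le\kappa R$. So it is a witness. ∎

**Charging groups.** A group need not come with a detour, since the guide may speed up along a straight route just after the service. We turn such a change of speed into excess by treating the clock as another coordinate.

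**Lemma 5.6.** $\sum_Gy_G\le W/100+O(\log k)\Lambda$.

*Proof.* Let $G$ have class $i$, and let $\alpha_G$ be the guide's main position at $S_G$. Let $P_G$ consist of $\alpha_G$ and the main positions of the members of $G$. Let $\rho$ be a member farthest from $z_G$, and put $D=d(\rho,z_G)$. Closing $P_G$ into a tour gives $\tau(G,z_G)\le\mathrm{exc}(P_G)+4D$. Hence
$$y_G\le\min\{\mathrm{exc}(P_G),v(G)\}+\min\{4D,v(G)\}.\tag{5}$$

*The first terms.* By (G2), the subsequences $P_G$ of one class form $400$ ordered families. Take a power of two $\beta=\Theta(\kappa)$ with $\beta\ge400\kappa$. Then $v(G)\le\beta2^i$ and $2^i|P_G|/\beta\le v(G)/200$. Since $\sum_Gv(G)\le W$, Lemma 5.2 shows that the first terms of (5) total at most $W/200+O(\log k)\Lambda$.

*Small second terms.* Groups with $D\le v(G)/800$ contribute at most $W/200$. By (4), groups with $\min\{D,v(G)\}\le\lambda_\rho/\kappa$ contribute at most $4\Lambda$.

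It remains to show that $\sum D=O(\log k)\Lambda$ over the other groups. The guide travels between $z_G$ and $\rho$ within the life of $\rho$, so $D\le\lambda_\rho$. Also $2^i\le v(G)\le\kappa2^i$. Thus these groups satisfy
$$\lambda_\rho<\kappa D\qquad\text{and}\qquad2^i/800<D<\kappa^22^i.\tag{6}$$

*Groups with witnesses.* If $(\alpha_G,D)$ has a witness, use the arc between $\alpha_G$ and the main position of $\rho$. By (G2), (6) and Lemma 5.3, such groups contribute $O(\log k)\Lambda$.

Let $S_G$ occur in block $t$ or in its closing, and let $R=d(\rho,p_{t-1})$. Let $e$ be the moment of the last reset of $\rho$, or of its arrival if it is never reset. By (G1), $e$ precedes $S_G$. Define $a\le t-1$ so that $e$ is a reset in closing $a$ or an arrival in block $a+1$. Blocks $a+1,\dots,t$ belong to the life of $\rho$, so $g_t-g_a<\kappa D$.

Each of the following cases gives a witness for $(\alpha_G,D)$. In each we assume that the earlier ones fail.

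1. If $c_t\ge\delta D$, use Lemma 5.4(a). If not, then $d(z_G,p_{t-1})\le\delta D$ and $|R-D|\le\delta D$, and the adversary does not serve $\rho$ in block $t$.
2. If the adversary serves $\rho$ before block $t$, use Lemma 5.4(c) with $u=t-1$.
3. If $d(p_a,p_{t-1})>2\delta R$, use Lemma 5.4(b) with $u=t-1$. If not, then $d(p_a,z_G)\le4\delta D$.
4. If $c_{a+1}\ge\delta D$, use Lemma 5.4(a) at $\partial_a$.

If all four cases fail, call $G$ *accelerating*. Then the guide is within $5\delta D$ of $z_G$ at moment $e$, and the adversary serves $\rho$ after $S_G$.

*Accelerating groups.* Assign to $G$ the power of two $\nu$ with $D/400<\nu2^i\le D/200$. By (6), only $O(\log k)$ values of $\nu$ occur. Fix one. We show that its groups have $\sum D=O(\Lambda)$.

Let $I_G=[s-v,o]$, where $s,v,o$ refer to $\rho$. Since $\rho$ is timely, $|I_G|\le81v<162\cdot2^i$, so $\nu|I_G|\le D$. The guide travels at least $D$ while the clock is in $I_G$.

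Let $U$ be the union of these intervals. A minimal subcover splits into two families of disjoint intervals, so $\nu|U|\le2\Lambda$.

Extend the guide's location by the real coordinate $\nu\,|U\cap[0,\text{clock}]|$. Measure distance as the maximum of the distances in the two coordinates. The extended guide follows a walk of length at most $3\Lambda$.

For each $G$, take the three points of this walk at $e$, at $S_G$, and at the adversary's service of $\rho$. By (G1), the first leg has length at least $\nu2^{i-1}>D/800$. The second has length at least $D$. The ends are at distance at most $(1+5\delta)D$. So the excess is at least
$$D/800-5\delta D\ge D/1600\ge\nu2^i/8 .$$
By (G2), the triples of one class form $400$ ordered families. Apply Lemma 5.2 with index $i+\log_2\nu$, with $\beta=64$, and with values $\nu2^i/16\ge D/6400$. It gives $\sum D=O(\Lambda)$, as required. ∎

We can now prove the main result.

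**Theorem 5.7.** *OnlMetric is a deterministic polynomial-time algorithm that is $O(\log k)$-competitive in every metric space.*

*Proof.* We have $B=0$. Theorem 3.2 and Lemmas 5.5 and 5.6 give $W\le0.8W+O(\log k)\Lambda$, so $W=O(\log k)\Lambda$.

Apart from the moves to new anchors, services cost at most $6W$. The server starts block $t$ at $p_{t-1}$, and each overflow service displaces it by at most $2w(S)$. So the moves to new anchors cost at most $2W+\Lambda$. Sweeps cost $O(\log k)\Lambda$, and the final clearing costs at most $2\,\mathrm{opt}$. Lemma 5.1 completes the proof. ∎

Running OnlFinite when $n\le k$, and OnlMetric otherwise, gives the following.

**Corollary 5.8.** *RBP has a deterministic polynomial-time $O(\log\min\{n,k\})$-competitive algorithm in every $n$-point metric space.*

## 6 Larger Adversary Buffers

Suppose now that the adversary has a buffer of size $h=\gamma k$, with $\gamma>1$. Guarantees in this setting are called *memory-robust* in [17]. Bienkowski et al. [6, Theorem 1] proved that, for each fixed $\gamma>1$, the offline optima with buffers $k$ and $h$ can differ by a factor $\Omega(\min\{k,\log n\})$ on $n$ equidistant points of a line. We match this bound in all spaces.

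**Theorem 6.1.** *For each fixed $\gamma>1$, the optimal competitive ratio over $n$-point metric spaces, against an adversary with buffer $\gamma k$, is $\Theta(\min\{k,\log n\})$. This holds for both deterministic and randomized algorithms.*

*Proof.* The lower bound is the cited result, which applies even to offline algorithms.

For OnlFinite, call a request early if $o>s+80\gamma v$. While the clock runs, the adversary holds at most $\gamma$ times as many requests as the algorithm. No credit is erased, so $Z\le\gamma(W+2\Lambda)$. Early requests thus still have total credit at most $(W+2\Lambda)/80$, and Theorem 3.2 remains valid.

The windows become $O(\gamma)$ times longer, so each move lies in $O(\gamma)$ windows per class. The rest of Section 4 is unchanged and gives ratio $O(\gamma\log n)$.

If $k<\log n$, serve every request on arrival instead. This costs no more than following the adversary and making a round trip to each new request. The distance to that request is at most the distance the adversary travels before serving it. At most $h+1$ requests are pending during any move of the adversary, so the ratio is at most $2h+3$. ∎

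## References

[1] A. Adamaszek, A. Czumaj, M. Englert, H. Räcke. Almost tight bounds for reordering buffer management. STOC 2011.

[2] A. Archer, M. Bateni, M. Hajiaghayi, H. Karloff. Improved approximation algorithms for prize-collecting Steiner tree and TSP. *SIAM J. Comput.* 40, 2011.

[3] Y. Azar, N. Touitou. Beyond tree embeddings: a deterministic framework for network design with deadlines or delay. FOCS 2020.

[4] S. Barman, S. Chawla, S. Umboh. A bicriteria approximation for the reordering buffer problem. ESA 2012. arXiv:1204.5823.

[5] M. Bienkowski, M. Böhm, J. Byrka, M. Chrobak, C. Dürr, L. Folwarczný, Ł. Jeż, J. Sgall, N. K. Thang, P. Veselý. Online algorithms for multi-level aggregation. ESA 2016. arXiv:1507.02378.

[6] M. Bienkowski, M. Böhm, Ł. Jeż, P. Laskoś-Grabowski, J. Marcinkowski, J. Sgall, A. Spyra, P. Veselý. Logarithmic price of buffer downscaling on line metrics. arXiv:1610.04915.

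[7] M. Bienkowski, M. Böhm, Y. Disser, J. Sgall, L. Thelen. Tight bounds for non-clairvoyant service with delay on the line. arXiv:2612.26361, 2026.

[8] A. Blum, S. Chawla, D. Karger, T. Lane, A. Meyerson, M. Minkoff. Approximation algorithms for orienteering and discounted-reward TSP. *SIAM J. Comput.* 37, 2007.

[9] M. Englert, H. Räcke. Reordering buffers with logarithmic diameter dependency for trees. SODA 2017.

[10] M. Englert, H. Räcke, M. Westermann. Reordering buffers for general metric spaces. *Theory of Computing* 6, 2010.

[11] M. Englert, M. Westermann. Reordering buffer management for non-uniform cost models. ICALP 2005.

[12] I. Gamzu, D. Segev. Improved online algorithms for the sorting buffer problem on line metrics. *ACM Trans. Algorithms* 6, 2009.

[13] M. Goemans, D. Williamson. A general approximation technique for constrained forest problems. *SIAM J. Comput.* 24, 1995.

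[15] P. Jones. Rectifiable sets and the traveling salesman problem. *Invent. Math.* 102, 1990.

[16] S. Khanna, J. Naor, D. Raz. Control message aggregation in group communication protocols. ICALP 2002.

[17] M. Kohler, H. Räcke. Reordering buffer management with a logarithmic guarantee in general metric spaces. ICALP 2017.

[18] H. Räcke, C. Sohler, M. Westermann. Online scheduling for sorting buffers. ESA 2002.

[19] N. Touitou. Improved and deterministic online service with deadlines or delay. STOC 2023.
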